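\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,geometry,times,enumerate}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\AC}{\ensuremath{\mathsf{AC}^0}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{property}{Property}
\newtheorem{definition}{Definition}

\begin{document}

\title{Linear Quantum Query Lower Bounds for DNF Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the DNF evaluation problem, a formula on $n$ variables is known in advance, and a quantum algorithm must find its value on a hidden assignment using few queries. A single term suffices to show that the formula is satisfied, but finding such a term can be expensive. The strongest lower bounds so far are $\Omega(n^{1-\delta})$ for polynomial-size DNF formulas, for any fixed $\delta>0$, and $\Omega(n/\log n)$ for all of \AC.

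We show that the true complexity is linear. For every $k\le\log n$ we give an explicit monotone DNF formula of width $k$ and polynomial size that requires $\Omega(n^{1-O(1/k)})$ queries, which is $\Omega(n)$ for $k=\lfloor\log n\rfloor$. A random polynomial-size formula requires $(1/2-\varepsilon)n$ queries, and the constant $1/2$ is optimal. We also prove that depth-$d$ circuits with $O(n)$ gates can require $n^{1-2^{-d}-o(1)}$ queries, matching the known upper bound at every depth. For $d=2$ this closes a gap left by Childs, Kimmel and Kothari, and gives a lower bound of $n^{5/4-o(1)}$ for verifying Boolean matrix products.
\end{abstract}

\section{Introduction}

In the \emph{DNF evaluation} problem, we fix a disjunction $f$ of terms, each a conjunction of at most $k$ literals over $n$ variables. We have quantum query access to an assignment $x$, and must compute $f(x)$. The number $k$ is the \emph{width} of $f$, and $Q(f)$ is the number of queries needed for error at most $1/3$. A nondeterministic algorithm needs only $k$ queries, since it can guess a satisfied term. A quantum algorithm has to search for the term, and the terms may overlap in ways that help it.

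The problem has been studied both for itself and as the simplest case of evaluating \AC{} circuits. Beame and Machmouchi~\cite{BM12} gave a depth-3 circuit that requires $\Omega(n/\log n)$ queries, and this is the best bound we know of for \AC. Sherstov~\cite{She22} gave, for each $\delta>0$, a constant-width DNF formula that requires $\Omega(n^{1-\delta})$ queries. The recent results of Gilani and Zhou~\cite{GZ26} give $n^{1-O(1/\sqrt k)-o(1)}$ for fixed width $k$, while the quantum walk of Ambainis~\cite{Amb07} uses $O(n^{k/(k+1)})$ queries. All these lower bounds are sublinear, and so one may ask: \emph{can every polynomial-size DNF formula, or even every \AC{} circuit, be evaluated with $o(n)$ quantum queries?}

We prove that this is impossible.

\begin{theorem}\label{thm:width}
There is an absolute constant $C$ such that for all large $n$ and all $1\le k\le\log n$, there is a monotone DNF formula $f$ on $n$ variables, of width at most $k$ and with $n^{O(1)}$ terms, such that $Q(f)=\Omega(n^{1-C/k})$. The formula can be constructed in time $n^{O(1)}$, and all implied constants are absolute.
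\end{theorem}

Together with the upper bound of~\cite{Amb07}, this determines the worst-case complexity at width $k$ to be $n^{1-\Theta(1/k)}$. Setting $k=\lfloor\log n\rfloor$ gives:

\begin{corollary}
There is an explicit monotone DNF formula of polynomial size and width $O(\log n)$ that requires $\Omega(n)$ quantum queries. In particular, the worst-case quantum query complexity of \AC{} is $\Theta(n)$.
\end{corollary}

Width $o(\log n)$ would not suffice.\footnote{The bound $O(n^{k/(k+1)})$ holds with an absolute constant for $k\le\log n$. Let $r=\lceil n^{k/(k+1)}\rceil$; we may assume $r\le n/2$. The Johnson graph on $r$-subsets has spectral gap at least $1/r$, and a fraction at least $((r-k)/n)^k=\Omega((r/n)^k)$ of the subsets contain a given term. The walk of~\cite{MNRS11} therefore costs $O(r+\sqrt r\,(n/r)^{k/2})=O(r)$.} If we give up explicitness, we can also find the leading constant. Every Boolean function can be computed with $n/2+O(\sqrt n)$ queries~\cite{vD98}, and DNF formulas come arbitrarily close to this.

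\begin{theorem}\label{thm:half}
Fix $0<\varepsilon<1/2$, and let $k=\lceil 40\varepsilon^{-2}\ln n\rceil$. Let $f$ be the disjunction of $2^{k-4}=n^{O(1/\varepsilon^2)}$ independent, uniformly random terms of width $k$. With probability $1-o(1)$ we have $Q(f)>(1/2-\varepsilon)n$.
\end{theorem}

The next question is how many terms are needed. Childs, Kimmel and Kothari~\cite{CKK12} showed that a formula with $K$ gates can be evaluated with $O(n^{1/2}K^{1/4})$ queries, and that this is nearly optimal at every depth from 3 on. They left depth 2 open: for $K=n$, their bounds are $\widetilde\Omega(n^{5/9})$ and $O(n^{3/4})$. Bun, Kothari and Thaler~\cite{BKT21} later showed that depth-$d$ circuits with $O(n)$ gates can be evaluated with $\widetilde O(n^{1-2^{-d}})$ queries. We match the exponents of both upper bounds.

\begin{theorem}\label{thm:size}
\leavevmode
\begin{enumerate}[(a)]
\item For all large $K$ and all $n\ge\sqrt K$, there is a monotone DNF formula on $n$ variables with at most $K$ terms that requires $n^{1/2}K^{1/4-o(1)}$ quantum queries.
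\item For every fixed $d\ge2$, there is a depth-$d$ circuit on $n$ variables with $O(n)$ AND and OR gates of unbounded fan-in that requires $n^{1-2^{-d}-o(1)}$ quantum queries.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:bmpv}
Given query access to three $n\times n$ Boolean matrices, deciding whether the third is the Boolean product of the first two requires $n^{5/4-o(1)}$ quantum queries.
\end{corollary}

\subsection{Overview of the Lower Bounds}

Our construction resembles an idea of Fischer, Gonen and Oshman~\cite{FGO17} from distributed computing, and Theorem~\ref{thm:width} follows their trade-off in $k$. They needed to place a large instance of set disjointness behind a small cut. They gave each of $n$ indices a \emph{name}, a $k$-subset of a universe of size about $kn^{1/k}$, and connected the two sides through this universe. The witness then has size $O(k)$, the lower bound loses a factor of about $n^{1/k}$, and $k=\Theta(\log n)$ gives a nearly extremal bound.

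We use names to place a large instance of \emph{unstructured search} behind a small set of variables. Searching $K$ items costs $\Omega(\sqrt K)$ queries~\cite{BBBV97}. We name each item by a $k$-subset of only $N\le\sqrt K$ variables, and call the item marked if the variables in its name take prescribed values. The existence of a marked item is a DNF formula of width $k$. When the variables range over an alphabet of size $n^{O(1/k)}$ and are written in unary, we obtain Theorem~\ref{thm:width}.

In~\cite{FGO17} it is enough for the names to be distinct. We need more, because one query touches many names at once. We require that every small set of variables has a large intersection with only a few names. We then compare a uniform input with an input in which one item is forced to be marked. For this item, we discard the part of the quantum state that depends on many variables of its name. A hybrid argument shows that little is discarded, on average over the items, and what remains behaves as it does on a uniform input.

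Theorem~\ref{thm:size} needs one more step. When $K$ is only $N^2$, a sharp rule for discarding loses too much, since a single query can push many names across the threshold. We replace it by a rule that changes slowly, which we build from projections onto a convex set.

\subsection{Related Work}

The adversary method with nonnegative weights cannot prove more than $O(\sqrt{nk})$ for width $k$~\cite{SS06}. The polynomial method does better: Bun and Thaler~\cite{BT17} showed that \AC{} has approximate degree $\Omega(n^{1-\delta})$, and~\cite{She22} extended this to constant-width DNF formulas. We do not improve these degree bounds. In fact, the formulas of Theorem~\ref{thm:half} have approximate degree $O(\sqrt n\log n)$, as we show after its proof.

Belovs and \v{S}palek~\cite{BS13} proved tight bounds for $k$-sum by planting a row of an orthogonal array. Belovs and Rosmanis~\cite{BR14} extended this to general certificate structures, using dual solutions of learning graphs. Their alphabets are polynomially large. Our use of limited independence comes from these papers, and our cutoffs play the role of their dual solutions.

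Reading the support of a Fourier character as the set of variables known to the algorithm is due to Zhandry~\cite{Zha19}. Belovs~\cite{Bel26} introduced the method of splitting the state at a knowledge threshold and transferring it to another input distribution. Gilani and Zhou~\cite{GZ26} applied it to planted Boolean certificates. Their work is the closest to ours, and their clique collision problem gives the bound for width $k$ quoted above. Our Lemma~\ref{lem:main} is a version of the same method, for decision problems and with real-valued thresholds. What we add is the choice of formulas, the two ways of controlling the transfer in Properties~\ref{prop:code} and~\ref{prop:random}, and the slowly changing cutoff of Lemma~\ref{lem:smooth}.

Ambainis, Ba\v{c}kurs, Smotrovs and de Wolf~\cite{ABSW13} showed that almost all Boolean functions require $(1/2-o(1))n$ queries, also by bounding the norm of a random matrix. Almost all such functions have exponential circuit size.

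The composition steps in Theorem~\ref{thm:size} and the reduction in Corollary~\ref{cor:bmpv} follow~\cite{CKK12}. That paper obtained $\widetilde\Omega(n^{19/18})$ for Boolean matrix product verification. Triangle detection also reduces to this problem, so the recent bound of Cornelissen, Gilani and Zhou~\cite{CGZ26} gives $\Omega(n^{13/12})$. The best upper bound we know of is $O(n^{3/2})$~\cite{BS06}.

\section{Preliminaries}

\paragraph{Notation.}
Logarithms are to base 2, unless written $\ln$. For $x\in\Z_q^N$ and $M\subseteq[N]$, we write $x_M$ for the restriction of $x$ to $M$, and $\supp x$ for the set of nonzero coordinates of $x$. The $j$-th unit vector is $e_j$. For $u\in\R^N$ we let $u(M)=\sum_{j\in M}u_j$.

\paragraph{The quantum query model.}
Let $\omega=e^{2\pi\mathrm{i}/q}$. An algorithm on inputs $x\in\Z_q^N$ works in a space with basis $\ket{j,b,c}$, where $j\in[N]$, $b\in\Z_q$, and $c$ labels the workspace. A query applies
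\[
O_x\ket{j,b,c}=\omega^{bx_j}\ket{j,b,c}.
\]
Up to a Fourier transform on $b$, this is the usual oracle that adds $x_j$ to a register. The initial state $\psi_0$ does not depend on $x$, and $\psi_{t+1}(x)=U_{t+1}O_x\psi_t(x)$ for fixed unitaries $U_1,U_2,\ldots$. After $T$ queries the algorithm accepts with probability $\norm{\Pi\psi_T(x)}^2$, where $\Pi$ is a fixed orthogonal projection.

\paragraph{Fourier multipliers.}
For a scalar-valued or vector-valued function $\phi$ on $\Z_q^N$, let $\norm\phi^2=\E_x\norm{\phi(x)}^2$, with $x$ uniform. We expand $\phi$ in the characters $\chi_y(x)=\omega^{\langle x,y\rangle}$. The \emph{multiplier} with \emph{symbol} $\lambda:\Z_q^N\to\R$ is the self-adjoint operator that maps $\chi_y$ to $\lambda(y)\chi_y$. It acts on vector-valued functions coordinate by coordinate, so it commutes with $U_t$ and $\Pi$.

A query multiplies coordinate $(j,b,c)$ of the state by $\chi_{be_j}$. By induction, $\psi_t$ involves only characters $\chi_y$ with $|\supp y|\le t$.

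\paragraph{Results that we use.}
\begin{enumerate}[(R1)]
\item \emph{Matrix Chernoff bound}~\cite[Theorem 1.1]{Tro12}. Let $X_1,\ldots,X_K$ be independent positive semidefinite matrices of dimension $D$, with $\norm{X_i}\le B$ and $\norm{\sum_i\E X_i}\le\mu$. For $0<\gamma\le1$,
\[
\Pr\Big[\big\lVert\textstyle\sum_iX_i\big\rVert\ge(1+\gamma)\mu\Big]\le D\,e^{-\gamma^2\mu/(3B)}.
\]
(The cited theorem has $\mu=\norm{\sum_i\E X_i}$. To allow a larger $\mu$, append constant multiples of the identity to the list.)
\item \emph{Hoeffding's inequality}~\cite{Hoe63}. If $M$ is a uniform $k$-subset of $[N]$, then $\Pr[\,|S\cap M|\ge(|S|/N+\gamma)k\,]\le e^{-2\gamma^2k}$. Also, $\sum_{l\le(1/2-\gamma)k}\binom kl\le 2^ke^{-2\gamma^2k}$.
\item \emph{Expanders}~\cite{GG81}, \cite[Theorem 8.2]{HLW06}. For every perfect square $m$ there is an explicit 8-regular multigraph on $m$ vertices whose nontrivial eigenvalues have absolute value at most $5\sqrt2$.
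\item \emph{Composition}~\cite{HLS07,Rei11}. For total Boolean functions $f$ and $g$, let $f\circ g$ apply $f$ to copies of $g$ on disjoint sets of variables. Then $Q(f\circ g)=\Omega(Q(f)Q(g))$. AND and OR on $m$ bits each require $\Omega(\sqrt m)$ queries~\cite{BBBV97}.
\end{enumerate}

\section{The Lower Bounds}

All three theorems come from one kind of formula and one lemma, with different choices of parameters. We first describe what they share.

\subsection{Informal Description of the Formulas}

\paragraph{Names and values.}
Each term has a name, which says which $k$ variables it reads, and a list of values that these variables must take. There are few enough terms that a uniform input is unlikely to satisfy any of them. Conditioning on any one term gives a distribution on satisfying inputs. The values will be random, or taken from a code. In both cases this conditioning, averaged over the terms, has little effect on a function that involves only a few variables of each name at a time.

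\paragraph{Cutoffs.}
For each term, a cutoff gives a weight between 0 and 1 to every set of variables that the algorithm might know. The weight starts at 1, and must drop to 0 before the set contains too much of the term's name. The lower bound is strong when adding one variable changes the weights only slightly, summed over all the terms. The cutoff is used only in the analysis and is not part of the formula.

\subsection{Formal Definition of the Formulas}

Fix integers $q\ge2$ and $N\ge k\ge1$. A \emph{formula} is given by \emph{names} $M_1,\ldots,M_K$, which are $k$-subsets of $[N]$, and \emph{values} $a_i\in\Z_q^{M_i}$. Repetitions are allowed. It computes the function
\[
F(x)=\bigvee_{i=1}^K\,[\,x_{M_i}=a_i\,],\qquad x\in\Z_q^N.
\]
For $q=2$ this is an ordinary DNF formula. For each $i$ we define a seminorm by
\[
\norm\phi_i^2=\E_x\big[\,\norm{\phi(x)}^2\ \big|\ x_{M_i}=a_i\,\big].
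\]

\begin{property}\label{prop:unary}
For every such $F$ there is a monotone DNF formula $f$ on $Nq$ Boolean variables, of width $k$ and with $K$ terms, such that $Q(f)\ge Q(F)/2$.
\end{property}
\begin{proof}
Take a variable $\xi_{j,\alpha}$ for each $j\in[N]$ and $\alpha\in\Z_q$, and let $f=\bigvee_i\bigwedge_{j\in M_i}\xi_{j,a_i(j)}$. Under the substitution $\xi_{j,\alpha}=[x_j=\alpha]$ we have $f(\xi)=F(x)$. A query to $\xi$ is simulated by computing and uncomputing $x_j$.
\end{proof}

\begin{definition}[Cutoff]
Let $T,w\ge1$ be integers. A \emph{$(T,w,L)$-cutoff} for the names $M_1,\ldots,M_K$ consists of functions $g_1,\ldots,g_K$ from the subsets of $[N]$ of size at most $T$ to $[0,1]$, such that:
\begin{enumerate}[(C1)]
\item $g_i(\emptyset)=1$;
\item $g_i(S)=0$ whenever $|S\cap M_i|\ge w$;
\item $\sum_i\big(g_i(S\cup\set j)-g_i(S)\big)^2\le L$ whenever $|S|<T$ and $j\in[N]$.
\end{enumerate}
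\end{definition}

\begin{property}\label{prop:sharp}
Suppose that for every $S$ of size at most $T$, at most $L$ indices $i$ satisfy $|S\cap M_i|\ge w$. Then $g_i(S)=[\,|S\cap M_i|<w\,]$ is a $(T,w,L)$-cutoff.
\end{property}
\begin{proof}
Only indices with $|(S\cup\set j)\cap M_i|\ge w$ contribute to (C3), and each contributes at most 1.
\end{proof}

A cutoff defines two kinds of multipliers.
\begin{itemize}
\item $G_i$ has symbol $g_i(\supp y)$ if $|\supp y|\le T$, and 0 otherwise.
\item For $j\in[N]$ and $b\in\Z_q$, $D_{i,j,b}$ has symbol $g_i(\supp(y+be_j))-g_i(\supp y)$ if $|\supp y|<T$, and 0 otherwise.
\end{itemize}
We call a list of multipliers $\Lambda_1,\ldots,\Lambda_K$ with symbols $\lambda_i$ \emph{$(w,\mu)$-light} if, for every $y$,
\[
|\lambda_i(y)|\le1,\qquad \lambda_i(y)=0\ \text{ when }|M_i\cap\supp y|>w,\qquad \sum_i\lambda_i(y)^2\le\mu.
\]
By Parseval's identity, such a list satisfies $\sum_i\norm{\Lambda_i\phi}^2\le\mu\norm\phi^2$.

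\begin{property}\label{prop:light}
For a $(T,w,L)$-cutoff, the list $(G_i)_i$ is $(w,K)$-light, and for all $j,b$ the list $(D_{i,j,b})_i$ is $(w,L)$-light.
\end{property}
\begin{proof}
The claim for $G_i$ follows from (C2). The supports of $y$ and $y+be_j$ differ at most in $j$. So if $|M_i\cap\supp y|>w$, then $g_i$ vanishes on both by (C2). The bound on the sum of squares is (C3).
\end{proof}

The next three properties compare $\norm\cdot_i$ with $\norm\cdot$. In all of them, $(\Lambda_i)_i$ is $(w,\mu)$-light, $\phi$ is scalar-valued, and
\[
B=\big|\set{z\in\Z_q^k:|\supp z|\le w}\big|.
\]
Group the characters in $\Lambda_i\phi$ by their restriction $z$ to $M_i$. This gives $\Lambda_i\phi(x)=\sum_z\chi_z(x_{M_i})\phi_z(x)$, where $z$ ranges over $B$ vectors and the functions $\phi_z$ do not depend on $x_{M_i}$. Hence
\begin{equation}\label{eq:expand}
\norm{\Lambda_i\phi}^2=\sum_z\norm{\phi_z}^2
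\qquad\text{and}\qquad
\norm{\Lambda_i\phi}_i^2=\Big\lVert\sum_z\chi_z(a_i)\phi_z\Big\rVert^2 .
\end{equation}

\begin{property}\label{prop:crude}
For any values $a_i$ we have $\norm{\Lambda_i\phi}_i^2\le B\norm{\Lambda_i\phi}^2$, and so $\sum_i\norm{\Lambda_i\phi}_i^2\le B\mu\norm\phi^2$.
\end{property}
\begin{proof}
Apply the Cauchy--Schwarz inequality in \eqref{eq:expand}.
\end{proof}

\begin{property}\label{prop:code}
If $a_i$ is drawn from a distribution in which any $2w$ coordinates are jointly uniform, then $\E_{a_i}\norm{\Lambda_i\phi}_i^2=\norm{\Lambda_i\phi}^2$.
\end{property}
\begin{proof}
For $z\ne z'$ in \eqref{eq:expand}, the vector $z-z'$ is nonzero and has support of size at most $2w$. Thus $\E\chi_{z-z'}(a_i)=0$, and the cross terms vanish.
\end{proof}

\begin{property}\label{prop:random}
Fix the names and the list $(\Lambda_i)_i$, and draw the values $a_i$ independently and uniformly. Except with probability at most $q^Ne^{-\mu/(48B)}$, every $\phi$ satisfies $\sum_i\norm{\Lambda_i\phi}_i^2\le\frac54\mu\norm\phi^2$.
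\end{property}
\begin{proof}
Let $E_i$ be multiplication by the function $q^k[x_{M_i}=a_i]$, and let $X_i=\Lambda_iE_i\Lambda_i$. These are independent positive semidefinite operators on a space of dimension $q^N$, and $\langle\phi,X_i\phi\rangle=\norm{\Lambda_i\phi}_i^2$. Property~\ref{prop:crude} and $|\lambda_i|\le1$ give $\norm{X_i}\le B$. Since $\E E_i=I$, we have $\sum_i\E X_i=\sum_i\Lambda_i^2$, which has norm at most $\mu$. Apply (R1) with $\gamma=1/4$.
\end{proof}

We can now state the lemma that turns a cutoff into a lower bound.

\begin{lemma}\label{lem:main}
Let $F$ be a formula with $K\le q^k/16$ terms, and fix a $(T,w,L)$-cutoff for its names. Suppose that for all scalar-valued $\phi$, all $j\in[N]$ and all $b\in\Z_q$,
\begin{align}
\frac1K\sum_i\norm{G_i\phi}_i^2&\le\frac54\norm\phi^2,\label{eq:A}\\
\frac1K\sum_i\norm{D_{i,j,b}\,\phi}_i^2&\le\frac1{100T^2}\norm\phi^2.\label{eq:B}
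\end{align}
Then $Q(F)>T$.
\end{lemma}
\begin{proof}
Suppose that some algorithm computes $F$ with $T$ queries, and let $\psi_0,\ldots,\psi_T$ be its states. We measure the discarded part of the state by
\[
\delta_t=\Big(\frac1K\sum_i\norm{(I-G_i)\psi_t}_i^2\Big)^{1/2}.
\]
The function $\psi_0$ is constant, so (C1) gives $\delta_0=0$.

Fix $t<T$, and let $\phi_{j,b,c}$ be coordinate $(j,b,c)$ of $\psi_t$. It involves only characters with $|\supp y|<T$. For such a character, the definitions give
\[
(I-G_i)(\chi_{be_j}\chi_y)=\chi_{be_j}\cdot\big((I-G_i)\chi_y-D_{i,j,b}\,\chi_y\big).
\]
Let $\Delta_i$ be the vector-valued function whose coordinate $(j,b,c)$ is $D_{i,j,b}\,\phi_{j,b,c}$. Since $G_i$ commutes with $U_{t+1}$, for every $x$ we obtain
\[
\big((I-G_i)\psi_{t+1}\big)(x)=U_{t+1}O_x\Big(\big((I-G_i)\psi_t\big)(x)-\Delta_i(x)\Big).
\]
The operator $U_{t+1}O_x$ is unitary for each $x$, and therefore
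\[
\norm{(I-G_i)\psi_{t+1}}_i\le\norm{(I-G_i)\psi_t}_i+\norm{\Delta_i}_i .
\]
Summing \eqref{eq:B} over the coordinates, and using $\norm{\psi_t}=1$, gives $\frac1K\sum_i\norm{\Delta_i}_i^2\le1/(100T^2)$. By the triangle inequality in $\R^K$, we get $\delta_{t+1}\le\delta_t+1/(10T)$. Hence $\delta_T\le1/10$.

Now consider the acceptance probabilities. Every $x$ with $x_{M_i}=a_i$ satisfies $F$, so $\norm{\Pi\psi_T}_i^2\ge2/3$ for each $i$. A uniform $x$ satisfies $F$ with probability at most $Kq^{-k}\le1/16$, so $\norm{\Pi\psi_T}^2\le1/3+1/16<2/5$. Since $\Pi$ is a projection that commutes with $G_i$,
\[
\norm{\Pi\psi_T}_i\le\norm{G_i\Pi\psi_T}_i+\norm{(I-G_i)\psi_T}_i .
\]
Take the root mean square over $i$, and apply \eqref{eq:A} to each coordinate of $\Pi\psi_T$. This gives
\[
\sqrt{2/3}\le\sqrt{\tfrac54\cdot\tfrac25}+\delta_T\le\sqrt{1/2}+\tfrac1{10}.
\]
The left side is more than $0.81$ and the right side is less than $0.81$, a contradiction.
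\end{proof}

\subsection{The Family of Narrow Formulas}

Here the names are walks on an expander, used as a sampler in the manner of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS87}. The values are the words of a linear code.

Let $n$ be large, and let $k$ be a multiple of 8 with $2560\le k\le\log n$. Set
\[
\rho=\lceil(16\log n)/k\rceil+10,
\]
and choose a prime $q$ between $2^{80\rho}$ and $2^{80\rho+1}$. Then $q=O(n^{1280/k})=O(\sqrt n)$. Let $m$ be the largest perfect square not exceeding $n/(kq)$, so that $m\ge n/(4kq)$. Finally, set
\[
N=km,\qquad w=k/4,\qquad T=\lfloor2^{-\rho}N/8\rfloor .
\]
Note that $Nq\le n$ and $T=\Omega(n^{1-1296/k})$.

\paragraph{The names.}
Take the $(6\rho)$-th power of the graph in (R3). It has degree $2^{18\rho}$. Since $(5\sqrt2/8)^6<1/2$, the nontrivial eigenvalues of its transition matrix $W$ have absolute value at most $2^{-\rho}$. Identify $[N]$ with $[k]\times[m]$, and call $\set l\times[m]$ the $l$-th \emph{layer}. Each walk $v_1,\ldots,v_k$, counted with edge multiplicities, gives the name $\set{(l,v_l):l\in[k]}$.

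\paragraph{The values.}
Choose $h_1,\ldots,h_k\in\Z_q^{3k/4}$ so that any $k/2$ of them are linearly independent. This can be done greedily: each new vector must avoid at most $2^kq^{k/2}<q^{3k/4}$ points. For each $u\in\Z_q^{3k/4}$, form the word $(\langle h_1,u\rangle,\ldots,\langle h_k,u\rangle)$. When $u$ is uniform, any $k/2=2w$ of its coordinates are jointly uniform.

\medskip
The formula $F$ has one term for each pair of a walk and a vector $u$. The $l$-th coordinate of the word is the value required in layer $l$.

\begin{property}\label{prop:count}
The number of terms satisfies $K\le q^k/16$, and $q^k=n^{O(1)}$.
\end{property}
\begin{proof}
We have $K\le m\,2^{18\rho k}q^{3k/4}$. Also $16m\le n^{32}\le2^{2\rho k}$ and $2^{20\rho k}\le q^{k/4}$, which gives the first claim. The second follows from $\rho k\le27\log n$.
\end{proof}

\begin{property}\label{prop:walk}
If $|S|\le T$, then the name $M$ of a uniform walk satisfies $|S\cap M|\ge w$ with probability at most $1/(100T^2)$.
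\end{property}
\begin{proof}
Call a layer \emph{sparse} if $S$ contains at most $2^{-\rho}m$ of its elements. At most $k/8$ layers are not sparse. So if $|S\cap M|\ge k/4$, the walk meets $S$ in at least $r=k/8$ sparse layers.

Fix sparse layers $l_1<\cdots<l_r$, and let $P_1,\ldots,P_r$ be the coordinate projections of $\R^m$ onto the parts of $S$ in these layers. Let $\mathbf u$ be the constant unit vector. The probability of meeting $S$ in all of these layers is
\[
\big\langle\mathbf u,\ P_1W^{l_2-l_1}P_2\cdots W^{l_r-l_{r-1}}P_r\,\mathbf u\big\rangle .
\]
We have $\norm{P_s\mathbf u}^2\le2^{-\rho}$, and every positive power of $W$ is within $2^{-\rho}$ of $\mathbf u\mathbf u^{\top}$ in operator norm. Hence $\norm{P_sW^{l_{s+1}-l_s}P_{s+1}}\le2^{1-\rho}$, and the probability is at most $2^{-\rho}(2^{1-\rho})^{r-1}\le(2^{1-\rho})^r$. A union bound over the choices of layers gives
\[
2^k(2^{1-\rho})^{k/8}=2^{k(9-\rho)/8}\le2^{-k/8}n^{-2}\le\frac1{100T^2}.\qedhere
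\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Take $C=2600$. For $k<2560$, the formula consisting of one variable suffices. Otherwise, round $k$ down to a multiple of 8, which loses at most a factor of 2, and construct $F$ as above.

By Properties~\ref{prop:sharp} and~\ref{prop:walk}, the names have a $(T,w,L)$-cutoff with $L=K/(100T^2)$, in which $g_i$ depends only on the name $M_i$. Let $(\Lambda_i)_i$ be the list $(G_i)_i$ or one of the lists $(D_{i,j,b})_i$. The terms that come from a given walk share the same $\Lambda_i$, and their values run over all the words. Applying Property~\ref{prop:code} to each walk gives
\[
\sum_i\norm{\Lambda_i\phi}_i^2=\sum_i\norm{\Lambda_i\phi}^2 .
\]
With Property~\ref{prop:light}, this proves \eqref{eq:A} and \eqref{eq:B}. By Property~\ref{prop:count} and Lemma~\ref{lem:main}, $Q(F)>T$.

Property~\ref{prop:unary} now gives a monotone DNF formula on at most $n$ variables that requires $\Omega(n^{1-C/k})$ queries. We pad it with unused variables. Each step of the construction takes time polynomial in $n$ and $q^k$.
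\end{proof}

\subsection{The Family of Random Formulas}

To approach $n/2$ queries we cannot afford the unary encoding. We therefore take $q=2$ and use random values.

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Let $N=n$ be large, and set
\[
K=2^{k-4},\qquad T=\lfloor(1/2-\varepsilon)N\rfloor,\qquad w=\lceil(1/2-\varepsilon/2)k\rceil,\qquad L=K/N^3 .
\]
Note that $K\ge N^5$, so $L\ge N^2$. A uniform term has a uniform name and independent uniform values. We draw the names first.

Fix $S$ with $|S|\le T$. By (R2), each name has $|S\cap M_i|\ge w$ with probability at most $e^{-\varepsilon^2k/2}\le N^{-20}$. By the Chernoff bound, this happens for at least $L$ names with probability at most $(eKN^{-20}/L)^L\le2^{-N^2}$. There are at most $2^N$ sets $S$. So with probability $1-o(1)$, Property~\ref{prop:sharp} gives a $(T,w,L)$-cutoff. Fix such names.

Since $w\le(1/2-\varepsilon/4)k$, (R2) also gives $B\le2^ke^{-\varepsilon^2k/8}\le16K/N^5$. Thus $K/B\ge L/B\ge N^2/16$. Draw the values, and apply Property~\ref{prop:random} to $(G_i)_i$ with $\mu=K$, and to each of the $2N$ lists $(D_{i,j,b})_i$ with $\mu=L$. The total failure probability is at most $(2N+1)2^Ne^{-N^2/768}=o(1)$.

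If there is no failure, then \eqref{eq:A} holds. So does \eqref{eq:B}, because $\frac54N^{-3}\le1/(100T^2)$. Lemma~\ref{lem:main} gives $Q(f)\ge T+1>(1/2-\varepsilon)n$.
\end{proof}

The polynomial method cannot prove this theorem. A fixed input satisfies $n$ or more terms with probability at most $\binom Kn2^{-kn}\le16^{-n}$, so with probability $1-o(1)$ no input does. The number of satisfied terms is a polynomial of degree $k$. A univariate polynomial of degree $O(\sqrt n)$ approximates the indicator of $\set{1,\ldots,n}$ on $\set{0,\ldots,n}$~\cite{NS94}. Composing the two approximates $f$ with degree $O(k\sqrt n)$.

\subsection{The Family of Small Formulas}

We now reduce the number of terms to $N^2$. For \eqref{eq:B} we then need $L=N^{o(1)}$. The cutoff of Property~\ref{prop:sharp} is too abrupt for this: a set $S$ can bring $N^{1-o(1)}$ names that share a variable $j$ to just below the threshold.

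Let $N$ be large, and set
\[
q=2,\qquad K=N^2,\qquad k=\lceil2\log N\rceil+4,\qquad \sigma=2^{\lceil(\log N)^{3/4}\rceil},
\]
\[
\tau=\lceil4\log N/\log\sigma\rceil,\qquad w=\tau^2+2,\qquad T=\lfloor N/\sigma^3\rfloor .
\]
Then $K\le2^k/16$, $\sigma=N^{o(1)}$, $\sigma^\tau\ge N^4$, and $w=O(\sqrt{\log N})$. For large $N$ we also have
\begin{equation}\label{eq:params}
k^4\le\sigma,\qquad 100\tau^2\le\sigma,\qquad B\le(k+1)^w\le\sigma .
\end{equation}

\begin{property}\label{prop:expand}
There are names $M_1,\ldots,M_K$ such that for every $U\subseteq[N]$ with $|U|\le N/\sigma^2$, at most $|U|$ indices $i$ satisfy $|U\cap M_i|\ge\tau$.
\end{property}
\begin{proof}
Choose the names independently and uniformly. The empty set causes no problem, so fix $U$ of size $r$, where $1\le r\le N/\sigma^2$. One name meets $U$ in at least $\tau$ elements with probability at most $\binom k\tau(r/N)^\tau\le(k/\sigma^2)^\tau\le N^{-4}$. So some $r$ names do this with probability at most $K^rN^{-4r}=N^{-2r}$. There are at most $N^r$ sets of size $r$, and $\sum_{r\ge1}N^{-r}<1$.
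\end{proof}

Fix these names. In the rest of this subsection, the norm of a vector in $\R^N$ or $\R^K$ is the unnormalized Euclidean norm, and $t_+=\max(t,0)$.

\begin{property}\label{prop:excess}
If $u\in[0,1]^N$ and $\norm u^2\le T$, then $\sum_i(u(M_i)-\tau)_+^2\le\sigma\norm u^2$.
\end{property}
\begin{proof}
Let $U=\set{j:u_j>1/k}$. Then $|U|\le k^2\norm u^2\le N/\sigma^2$. If $|U\cap M_i|\le\tau-1$, then $u(M_i)\le(\tau-1)+k\cdot(1/k)=\tau$, and index $i$ contributes nothing. By Property~\ref{prop:expand} there are at most $|U|$ other indices, and each contributes at most $k^2$. The sum is at most $k^4\norm u^2\le\sigma\norm u^2$.
\end{proof}

\begin{lemma}\label{lem:smooth}
These names have a $(T,w,\sigma^2\tau^2)$-cutoff.
\end{lemma}
\begin{proof}
Consider the closed convex set
\[
\mathcal K=\set{(v,s)\in\R_{\ge0}^N\times\R_{\ge0}^K\ :\ v(M_i)\le\tau+\sigma s_i\text{ for all }i}.
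\]
For $u\in[0,1]^N$ with $\norm u^2\le T$, let $(v,s)$ be the point of $\mathcal K$ nearest to $(u,0)$. Define $\Phi(u)=u-v$ and $\Psi(u)=s$. These maps have four properties.
\begin{enumerate}[(i)]
\item $0\le\Phi(u)\le u$ coordinatewise. Indeed $v\ge0$, and if $v_j>u_j$, then lowering $v_j$ to $u_j$ would give a nearer point of $\mathcal K$.
\item $u(M_i)\le\tau+\sigma\Psi(u)_i+\Phi(u)(M_i)$ for all $i$. This restates $(v,s)\in\mathcal K$.
\item $\norm{\Phi(u)}^2\le\norm u^2/\sigma$. To see this, let $s^*_i=(u(M_i)-\tau)_+/\sigma$. Then $(u,s^*)\in\mathcal K$, so $\norm{\Phi(u)}^2\le\norm{s^*}^2\le\norm u^2/\sigma$ by Property~\ref{prop:excess}.
\item $\Phi$ and $\Psi$ are both 1-Lipschitz. Let $P$ be the nearest-point map onto $\mathcal K$. Convexity gives $\langle p-Pp,\,Pp'-Pp\rangle\le0$ for all $p,p'$. Adding the same inequality with $p,p'$ exchanged shows that $(p-Pp)-(p'-Pp')$ has nonnegative inner product with $Pp-Pp'$. These two vectors sum to $p-p'$, so the first has norm at most $\norm{p-p'}$. For $p=(u,0)$ we have $p-Pp=(\Phi(u),-\Psi(u))$, and the claim follows.
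\end{enumerate}

Given $S$ with $|S|\le T$, let $u^0$ be its indicator vector. For $l=0,\ldots,\tau-1$, let $u^{l+1}=\Phi(u^l)$ and $s^l=\Psi(u^l)$. By (i), every $u^l$ lies in the domain of $\Phi$ and $\Psi$. Define
\[
g_i(S)=\Big(1-\sigma\sum_{l=0}^{\tau-1}s^l_i\Big)_+\in[0,1].
\]
We check the three conditions.

If $S=\emptyset$, then all the vectors $u^l$ and $s^l$ are zero, because $(0,0)\in\mathcal K$. This gives (C1).

By (iii), $\norm{u^\tau}^2\le N\sigma^{-\tau}\le N^{-3}$, so $u^\tau(M_i)\le1$. Applying (ii) to $u^0,\ldots,u^{\tau-1}$ in turn gives
\[
|S\cap M_i|=u^0(M_i)\le\tau^2+\sigma\sum_ls^l_i+1 .
\]
If $|S\cap M_i|\ge w=\tau^2+2$, then $\sigma\sum_ls^l_i\ge1$, and $g_i(S)=0$. This gives (C2).

Finally, adding one element to $S$ moves $u^0$ by at most 1. By (iv) and induction, it moves each $u^l$ and each $s^l$ by at most 1. The function $t\mapsto t_+$ is 1-Lipschitz, so the vector $(g_i(S))_i$ moves by at most $\sigma\tau$. This gives (C3).
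\end{proof}

\begin{lemma}\label{lem:small}
For all large $N$ there is a monotone DNF formula $f_N$ on $2N$ variables with $N^2$ terms such that $Q(f_N)\ge N^{1-o(1)}$.
\end{lemma}
\begin{proof}
Use the cutoff of Lemma~\ref{lem:smooth}, and draw the values at random. By Property~\ref{prop:random} with $\mu=K$, inequality \eqref{eq:A} fails with probability at most $2^Ne^{-N^2/(48\sigma)}<1$. Fix values for which it holds. By Properties~\ref{prop:light} and~\ref{prop:crude}, and by \eqref{eq:params},
\[
\frac1K\sum_i\norm{D_{i,j,b}\,\phi}_i^2\le\frac{B\sigma^2\tau^2}{N^2}\norm\phi^2\le\frac{\sigma^4}{100N^2}\norm\phi^2\le\frac1{100T^2}\norm\phi^2 .
\]
This is \eqref{eq:B}. Lemma~\ref{lem:main} gives $Q(F)>T=N^{1-o(1)}$, and Property~\ref{prop:unary} gives $f_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
(a) Given $n$ and the bound $K$ on the number of terms, let $N=\lfloor\sqrt K/2\rfloor$ and $m=\lfloor n/(2N)\rfloor\ge1$. Replace each variable of $f_N$ by an AND of $m$ new variables. Since $f_N$ is monotone, the result is again a monotone DNF formula. It has $N^2\le K$ terms and at most $n$ variables. By (R4), it requires
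\[
\Omega\big(N^{1-o(1)}\sqrt m\big)=n^{1/2}K^{1/4-o(1)}
\]
queries.

(b) Let $f_N^*$ be obtained from $f_N$ by exchanging AND and OR gates. Then $f_N^*(\xi)=\neg f_N(\neg\xi)$, so $Q(f_N^*)=Q(f_N)$. For $l=1,\ldots,d-1$, let $N_l=\lfloor n^{2^{-l}}/2\rfloor$. Let $H_l$ be $f_{N_l}$ if $l$ is odd, and $f^*_{N_l}$ if $l$ is even. Let $H_d$ be a single gate of fan-in $m=\lfloor n^{2^{-(d-1)}}\rfloor$, of the same type as the bottom gates of $H_{d-1}$.

The composition $H_1\circ\cdots\circ H_d$ has at most $m\prod_l(2N_l)\le n$ variables. By (R4), it requires
\[
\Omega\Big(\sqrt m\,\prod_{l=1}^{d-1}N_l^{1-o(1)}\Big)=n^{2^{-d}+1-2^{-(d-1)}-o(1)}=n^{1-2^{-d}-o(1)}
\]
queries.

It remains to count gates. The top gate of $H_{l+1}$ has the same type as the bottom gates of $H_l$. We can therefore delete it and connect its inputs directly to every gate that it fed. What remains is the output gate, together with the bottom gates of all copies of $H_1,\ldots,H_{d-1}$, so the depth is $d$. There are at most $n^{1-2^{-(l-1)}}$ copies of $H_l$, and each has $N_l^2\le n^{2^{-(l-1)}}$ bottom gates. The total is at most $1+(d-1)n$.
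\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bmpv}]
Take the formula $f$ of Theorem~\ref{thm:size}(a) with $K=n$, repeating terms so that there are exactly $n$. Let $A_{ij}=1$ if term $i$ contains variable $j$, and $A_{ij}=0$ otherwise. Given $n$ assignments $\xi^1,\ldots,\xi^n$, let $X_{jl}=\neg\xi^l_j$.

Entry $(i,l)$ of the Boolean product $AX$ is 0 exactly when $\xi^l$ satisfies term $i$. So $AX$ differs from the all-ones matrix exactly when $\bigvee_lf(\xi^l)=1$. By (R4), deciding this requires $\Omega(\sqrt n\,Q(f))=n^{5/4-o(1)}$ queries.
\end{proof}

\end{document}
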